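\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\gain}{gain}
\DeclareMathOperator{\dens}{dens}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}

\title{Better Orienteering in Undirected Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\textsf{Orienteering} asks for a walk between two given vertices of an undirected graph that stays within a length budget and collects as much reward as possible. The problem is \textsf{APX}-hard, and its best known approximation ratio has been $2+\eps$ [Chekuri--Korula--P\'al, SODA 2008].

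We break the barrier of two with a deterministic polynomial-time $1.876$-approximation. We start from the path-splitting argument used for \textsf{$k$-Detour} [Akmal--Vassilevska Williams--Williams--Xu, ESA 2023], which cuts a nearly shortest path at distance layers so that its pieces can be found in disjoint subgraphs. We apply this argument from many centers and at all scales. This lets dynamic programming recover any walk, apart from pieces whose diameters sum to a tiny fraction of the walk's detour.

For the remaining pieces, we use the same splitting to obtain a Lagrangian multiplier preserving $1.829$-approximation for \textsf{Prize-Collecting TSP}. The best previous guarantee of this kind was $2$ [Goemans--Williamson, SICOMP 1995].
\end{abstract}

\section{Introduction}

One of the basic problems of vehicle routing is to make the best use of a limited travel budget:
\begin{framed}
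\noindent\textsf{Orienteering}\\
\textbf{Given:} An undirected graph with edge lengths and vertex rewards, vertices $s$ and $t$, and a budget $L$.\\
\textbf{Find:} A walk from $s$ to $t$ of length at most $L$ that maximizes the total reward of the distinct vertices it visits.
\end{framed}
A $\beta$-approximation must respect the budget exactly and collect a $1/\beta$ fraction of the optimal reward. Blum, Chawla, Karger, Lane, Meyerson, and Minkoff~\cite{Blum} proved that the problem is \textsf{APX}-hard, and gave a $4$-approximation for the version in which $t$ is free. Bansal, Blum, Chawla, and Meyerson~\cite{Bansal} obtained ratio $3$ with both ends prescribed. In 2008, Chekuri, Korula, and P\'al~\cite{CKP} lowered this to $2+\eps$. To our knowledge, that ratio has not been improved in general graphs.

These algorithms rest on two auxiliary problems.
\begin{enumerate}
\item \textbf{Collecting a given reward with a small detour.} The \emph{excess} of a walk is its length minus the distance between its ends.
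\begin{framed}
\noindent\textsf{Min-Excess Path}\\
\textbf{Given:} A graph with lengths and rewards, vertices $s$ and $t$, and a quota $k$.\\
\textbf{Find:} A walk from $s$ to $t$ with reward at least $k$ and minimum excess.
\end{framed}
Excess is also the parameter of the \textsf{$k$-Detour} problem~\cite{BCDF,AVWX}, which asks whether an unweighted graph has a simple $st$-path of excess exactly $k$. Algorithms for both problems cut a solution at layers of vertices that are equally far from $s$.

\item \textbf{Trading length against reward.} The pieces between the cuts are found by relaxing the quota to a penalty.
\begin{framed}
\noindent\textsf{Prize-Collecting TSP}\\
\textbf{Given:} A graph with lengths, a root $r$, and vertex penalties $\pi$.\\
\textbf{Find:} A closed walk $T$ through $r$ minimizing $\len(T)+\pi(V\setminus V(T))$.
\end{framed}
An $a$-approximation is \emph{Lagrangian multiplier preserving} (LMP) if its output satisfies
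\[\len(T)+a\cdot\pi(V\setminus V(T))\le a\cdot\mathrm{OPT}.\]
This stronger guarantee is needed because an optimal route may visit only a tiny part of the graph. Ordinary ratios below $2$ are known~\cite{ABHK,BKN}, but the best LMP ratio we are aware of is the factor $2$ of Goemans and Williamson~\cite{GW}.
\end{enumerate}

The factor $2$ for \textsf{Orienteering} and the LMP factor $2$ have the same cause: the algorithms build a tree and walk along its edges twice. When every vertex must be visited, the Christofides--Serdyukov algorithm avoids this doubling. Can it be avoided when the algorithm must also choose which vertices to visit?

\subsection*{Our Results}

We show that it can.

\begin{theorem}\label{thm:orient}
In undirected graphs, \textsf{Orienteering} has a deterministic polynomial-time $1.876$-approximation.
\end{theorem}
\noindent This improves on the ratio $2+\eps$ of~\cite{CKP}. By setting $s=t$ or trying all endpoints, it also covers closed tours and walks with free ends.

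\begin{theorem}\label{thm:lmp}
In undirected graphs, \textsf{Prize-Collecting TSP} has a deterministic polynomial-time LMP $1.829$-approximation.
\end{theorem}
\noindent This improves on the LMP ratio $2$ of~\cite{GW}.

Both theorems depend on Lemma~\ref{lem:split}, which extends the path splitting that Akmal, Vassilevska Williams, Williams, and Xu~\cite{AVWX} use for \textsf{$k$-Detour}. The algebraic part of their algorithm plays no role here. Our running times are polynomials of very large degree, which we have not tried to reduce.

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:overview} explains our approach. Section~\ref{sec:split} proves the splitting lemma and its algorithmic consequences. Section~\ref{sec:pc} gives the prize-collecting algorithm. We derive both theorems in Section~\ref{sec:app} and list open problems in Section~\ref{sec:concl}. Appendix~\ref{sec:related} covers further related work.

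\section{Preliminaries}\label{sec:prelim}

We work in the shortest-path metric $(V,d)$ of the graph, with $n=|V|$. All input numbers are nonnegative rationals. We identify points at distance zero and add up their weights.

A \emph{walk} $W$ is a nonempty sequence of points, called its \emph{stops}. Consecutive stops form a \emph{step}. We write $\len(W)$ for its length, $V(W)$ for its set of points, and $\diam(W)$ for the diameter of that set. For a weight function $f$, we let $f(W)=\sum_{v\in V(W)}f(v)$. As in Chen and Har-Peled~\cite{CH}, we use a refined notion of excess: $\ex_q(W)$ is the least total excess of at most $q$ walks whose concatenation is $W$.

Given a nonempty set $A$ of \emph{roots}, an \emph{$A$-family} $\cT$ is a possibly empty collection of closed walks, each starting at a root. Its length is their total length. The set $V(\cT)$ consists of $A$ and all points on these walks, and $f(\cT)=\sum_{v\in V(\cT)}f(v)$.

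A \emph{$b$-region} is a subset of $V$ that is a Boolean combination of at most $b$ balls centered in $V$. For fixed $b$ there are polynomially many $b$-regions. A step \emph{crosses} a set if exactly one of its ends lies in the set. A \emph{$b$-splitting} of a walk $W$ is a binary tree of nonempty $b$-regions such that
\begin{itemize}
\item the root is $V$, and each internal region is partitioned by its two children, and
\item each region is crossed by at most $b$ steps of $W$.
\end{itemize}
A \emph{pass} is a maximal subwalk of $W$ that lies in one leaf. A \emph{$b$-skeleton} is a walk that has a $b$-splitting in which every pass has at most four stops.

We use two standard results.

\begin{fact}[{\cite[Theorem 1.2]{Heinonen}}]\label{fact:vitali}
Every family of balls of bounded radii in a metric space has a pairwise disjoint subfamily whose fivefold enlargements cover the union of the family.
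\end{fact}

\begin{fact}[{\cite{Edmonds} and \cite[Theorem 6.5.11]{GLS}}]\label{fact:base}
Let $g$ be an integer-valued submodular function on a set $K$, computable in polynomial time, with $g(\emptyset)=0$. An ordering $v_1,v_2,\dots$ of $K$ defines the \emph{greedy vector}
\[\tau(v_i)=g(\{v_1,\dots,v_i\})-g(\{v_1,\dots,v_{i-1}\}).\]
Suppose a rational vector $x$ satisfies $x(S)\le g(S)$ for all $S\subseteq K$, with equality for $S=K$. Then $x$ can be written, in deterministic polynomial time, as a convex combination of at most $|K|+1$ greedy vectors.
\end{fact}

Throughout, $\theta=5/7$ and $\alpha=2\theta+1/\theta-1=64/35<1.8286$.

\section{Technical Overview}\label{sec:overview}

\subsection{Previous Splitting Algorithms}

A path from $s$ must meet every distance layer up to that of its endpoint. If its excess is $k$, little length remains for visiting layers again. Bez\'akov\'a, Curticapean, Dell, and Fomin~\cite{BCDF} used this to cut the path into short pieces that occupy disjoint ranges of layers. Akmal et al.~\cite{AVWX} showed that in undirected graphs, pieces of length $3k/2+1$ suffice. Pieces in different ranges cannot collide, so a dynamic program can find them independently.

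Blum et al.~\cite{Blum} had earlier used a weighted relative of this idea for \textsf{Min-Excess Path}. Their dynamic program finds the stretches that move steadily away from $s$. Every other stretch is handed to a subroutine based on tree doubling.

\subsection{Previous Prize-Collecting Algorithm}

In moat growing~\cite{GW}, clusters of vertices expand at unit speed for as long as their prizes can pay. Each unit of growth uses up two units of length of any tour that visits the cluster. It also contributes two units to the resulting tree, and hence four to the doubled tree.

For \textsf{Steiner Forest}, a similar factor of two was recently overcome~\cite{AGHJM,GT}. Gupta and Traub~\cite{GT} buy components that connect many moats cheaply, contract them, and replay the growth with the original stopping times. Their components have constantly many terminals, so they can be enumerated. For tours, the natural components are cycles. A useful cycle may have unboundedly many vertices, whose moats have very different sizes.

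\subsection{Our Improvement}

We generalize the splitting argument in two ways. A layer may be crossed a constant number of times, and we continue inside each piece using layers around new centers. The recursion stops only where the walk is very dense. Counting layers, as for \textsf{$k$-Detour}, shows that the dense part has length at most twice the excess. For a suitable density threshold, its pieces have far smaller total diameter.

The main difficulty is that a region deep in the recursion has many ancestors, so it might need a long description. We choose each new layer to avoid the places where the walk comes close to an older one. Only constantly many layers then matter for any region, and the dynamic program has polynomial size.

We use this result twice. First, it lets us search for profitable cycles of any size, provided that a cycle's value is the sum of some vertex weights minus the largest of them. The saving from connecting moats does not have this form, because many vertices share a moat. However, we record who paid for each unit of growth, and Fact~\ref{fact:base} writes these payments as an average of suitable weight vectors. We buy a cycle whenever it costs less than $\theta$ times the growth it makes redundant. The vertices of a tour of length $\ell$ spend at most about $2\ell$ on growth. At most about $\ell/\theta$ of this escapes the discount, so they pay about
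\[\theta\cdot2\ell+(1-\theta)\ell/\theta=\alpha\ell.\]

Second, splitting reduces \textsf{Orienteering} to regions of negligible diameter. There, any fraction of a tour can be cut out and closed up almost for free. This lets us meet the hard budget by combining two prize-collecting solutions.

\section{Splitting Algorithm}\label{sec:split}

\begin{lemma}\label{lem:split}
For every integer $q\ge1$ and every $\eta\in(0,1]$, there is a constant $b$ such that every walk $W$ in every metric has a $b$-splitting with
\[\sum_{\text{passes }Y}\diam(Y)+\sum_{\text{leaves }Q\text{ meeting }W}\diam(Q)\le\eta\cdot\ex_q(W).\]
\end{lemma}

The lemma only asserts that a splitting exists. The algorithm of Section~\ref{sec:dp} searches over all splittings.

\subsection{Existence}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
Let $e=\ex_q(W)$ and $P=V(W)$. Embed $V$ isometrically in $\mathbb{R}^n$ with the maximum norm, by $v\mapsto(d(v,u))_{u\in V}$. We write $d$ for this distance too, and $B(x,r)$ for its closed balls. Let $\gamma\colon[0,\len(W)]\to\mathbb{R}^n$ trace $W$ along straight segments at unit speed. With $|\cdot|$ denoting Lebesgue measure, define
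\[\mu(Z)=|\gamma^{-1}(Z)|,\qquad \dens(x)=\sup_{r>0}\frac{\mu(B(x,r))}{r},\qquad F_\lambda=\{t:\dens(\gamma(t))>\lambda\}.\]
The sets $F_\lambda$ are relatively open, and they shrink as $\lambda$ grows.

The first claim is our form of the layer count for detours.

\begin{claim}\label{cl:layers}
Let $J$ be an interval with $x,y\in\gamma(J)$. Let $Z$ be a countable union of balls whose radii sum to $S$. Then $|J\setminus\gamma^{-1}(Z)|\ge d(x,y)-2S$.
\end{claim}
\begin{proof}
On $J$, the $1$-Lipschitz function $t\mapsto d(x,\gamma(t))$ takes every value in $[0,d(x,y)]$. The values it takes on $\gamma^{-1}(Z)$ have measure at most $2S$.
\end{proof}

\begin{claim}\label{cl:dense}
If $\lambda\ge20q$, then $|F_\lambda|\le2e$.
\end{claim}
\begin{proof}
Around each point of $\gamma(F_\lambda)$, take a ball witnessing that its density exceeds $\lambda$. Apply Fact~\ref{fact:vitali}. Let $S$ be the sum of the radii of the disjoint balls, and let $Z$ be the union of their enlargements. By Claim~\ref{cl:layers}, each of the subwalks defining $e$ spends at most its excess plus $10S$ in $Z$. Hence
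\[\lambda S\le\mu(Z)\le e+10qS.\]
This gives $10qS\le e$, and so $|F_\lambda|\le\mu(Z)\le2e$.
\end{proof}

\paragraph*{Choosing the Constants}
Let $\lambda_i=10^{5i}\lceil340q/\eta\rceil$ for $0\le i<\lceil24/\eta\rceil$. The sets $F_{\lambda_i/17}\setminus F_{4800\lambda_i}$ are disjoint subsets of $F_{20q}$. By Claim~\ref{cl:dense}, we can fix some $\lambda=\lambda_i$ with
\begin{equation}\label{eq:band}
|F_{\lambda/17}\setminus F_{4800\lambda}|\le\eta e/12.
\end{equation}
Set $\Lambda=120\lambda$. Choose a power of two $\delta\le1/2$ so small that
\[m:=1+42\lambda\log_2(8/\delta)\quad\text{satisfies}\quad48m\Lambda\delta\le1.\]
The numbers $\lambda$, $\Lambda$, and $m$ are bounded in terms of $q$ and $\eta$.

\paragraph*{Choosing the Cuts}
The \emph{scales} are the powers of two from $\rho_{\max}$ down to $\rho_{\min}$. Here $\rho_{\max}\ge\max(\diam(V),\len(W))$, and $8\rho_{\min}$ is less than every positive distance in $V$. Define
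\[P_\rho=\{p\in P:\mu(B(p,r))\le\lambda r\text{ for all }r\ge\rho\}.\]
Then $P_\rho\subseteq P_{2\rho}$ and $P_{\rho_{\max}}=P$. Let $N_\rho$ be a maximal subset of $P_\rho$ with pairwise distances greater than $\rho$.

For each scale $\rho$ and each $x\in N_\rho$, we will choose a radius $R\in(\rho,2\rho)$. We call $(x,R)$ a \emph{cut of scale $\rho$}. Its two sides are $V\cap B(x,R)$ and $V\setminus B(x,R)$. A point $y$ is \emph{$\omega$-near} the cut if $|d(x,y)-R|\le\omega$.

\begin{claim}\label{cl:cuts}
The cuts can be chosen one at a time, in order of decreasing scale, so that each cut $(x,R)$ of scale $\rho$ satisfies the following.
\begin{enumerate}
\item The radius $R$ is not a distance in $V$. For every $\omega\in(0,\rho]$, the points of $\mathbb{R}^n$ that are $\omega$-near the cut have $\mu$-measure at most $\Lambda\omega$.
\item No point of $P$ is $\delta\rho$-near both this cut and an earlier cut.
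\end{enumerate}
Moreover, for every scale $\rho$, each $p\in P$ is $8\rho$-near at most $m$ cuts of scale at least $\rho$.
\end{claim}
\begin{proof}
Suppose $S\subseteq P$ has pairwise distances greater than $2\omega$. The balls $B(p,\omega)$ for $p\in S$ are disjoint. If there are at least two, then $\gamma$ spends time at least $\omega$ in each. Thus
\begin{equation}\label{eq:packing}
|S|\le\max\Big(1,\ \mu\Big(\bigcup_{p\in S}B(p,\omega)\Big)\Big/\omega\Big).
\end{equation}
In particular, a ball of radius $10\rho$ contains at most $42\lambda$ points of $N_\rho$. To see this, take $\omega=\rho/2$, and note that all the small balls lie within $21\rho$ of one point of $P_\rho$.

We first show that the last assertion holds for any initial sequence of cuts satisfying condition~2. By that condition, $p$ is $8\rho$-near at most one cut of scale at least $8\rho/\delta$. There are $\log_2(8/\delta)$ powers of two $\rho'$ in $[\rho,8\rho/\delta)$. If $p$ is $8\rho$-near a cut of such a scale, then its center is within $10\rho'$ of $p$. So the total is at most $m$.

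Now we choose the next radius, for $x\in N_\rho$. Let $\nu$ be the image under $d(x,\cdot)$ of the restriction of $\mu$ to $B(x,3\rho)$. Its total mass is at most $3\lambda\rho$. A radius violating the measure bound in condition~1 is the center of an interval $[R-\omega,R+\omega]$ of $\nu$-measure greater than $\Lambda\omega$. By Fact~\ref{fact:vitali}, such radii have measure at most $10\cdot3\lambda\rho/\Lambda=\rho/4$.

For condition~2, put $\omega=\delta\rho$. A point that is $\omega$-near the new cut lies within $3\rho$ of $x$. So an earlier cut matters only if $x$ is $4\rho$-near it, and there are at most $m$ such cuts. For each of them, consider the points of $P$ that are $\omega$-near it, and take a maximal subset with pairwise distances greater than $2\omega$. This subset has at most $2\Lambda$ points, by \eqref{eq:packing} and condition~1 with width $2\omega$. It suffices to have $|R-d(x,y)|>3\omega$ for all points $y$ in these subsets. This excludes radii of measure at most $m\cdot2\Lambda\cdot6\omega\le\rho/4$. Hence a valid radius remains.
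\end{proof}

Condition~1 has two consequences for a cut $(x,R)$ of scale $\rho$. First, at most $\Lambda/2$ steps cross it: for small $\omega$, each such step is $\omega$-near the cut for time at least $2\omega$. Second,
\begin{equation}\label{eq:sphere}
d(x,z)=R\quad\Longrightarrow\quad\dens(z)\le\Lambda.
\end{equation}
For radii $r\le\rho$ this is condition~1. For $r>\rho$ it follows from $B(z,r)\subseteq B(x,3r)$.

\paragraph*{Building the Tree}
Start with the single region $V$, and go through the scales in decreasing order. At scale $\rho$, first \emph{freeze} every current region that is disjoint from $P_\rho$. Frozen regions are leaves. Then apply the cuts of scale $\rho$ in turn to all other current regions, splitting a region whenever it meets both sides.

Suppose $Q$ is not frozen at the start of scale $\rho$, and pick $p\in Q\cap P_\rho$. If $\rho<\rho_{\max}$, then $p$ lies inside some cut $(x,R)$ of scale $2\rho$. Therefore
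\begin{equation}\label{eq:small}
Q\subseteq B(x,R)\subseteq B(p,8\rho)\quad\text{and}\quad\diam(Q)\le8\rho.
\end{equation}
Note that $p$ is $8\rho$-near this cut. If $\rho=\rho_{\max}$, then all of $V$ has diameter at most $\rho$.

A region obtained from $Q$ during scale $\rho$ is the intersection of one side of each cut applied so far. If $p$ is not $8\rho$-near a cut, then all of $V\cap B(p,8\rho)$ is on one side of it, and the cut can be dropped from the intersection. By Claim~\ref{cl:cuts}, at most $m$ cuts remain. Every step that crosses the region crosses one of them. We thus have a $b_0$-splitting, with $b_0=m\Lambda$.

\paragraph*{Bounding the Passes}
Leaves that were never frozen have diameter zero. So consider a pass $Y$, with first stop $u$, in a leaf frozen at scale $\rho$. By \eqref{eq:small} at scale $2\rho$, this leaf lies in a region of diameter at most $16\rho$ that contains a point $p\in P_{2\rho}$. Since $u\notin P_\rho$, some $r_0\ge\rho$ satisfies $\mu(B(u,r_0))>\lambda r_0$. It follows that
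\begin{equation}\label{eq:heavy}
\gamma^{-1}(B(u,16r_0))\subseteq F_{\lambda/17}.
\end{equation}

\subparagraph*{Case 1: $Y$ is the first pass of $W$.}
By \eqref{eq:heavy} and Claim~\ref{cl:dense}, we have $\lambda\rho\le2e$. Hence $\diam(Y)\le32e/\lambda\le\eta e/6$.

\subparagraph*{Case 2: $Y$ is a later pass.}
The step leading to $u$ crosses a cut. By \eqref{eq:sphere}, its segment contains a point $z$ with $\dens(z)\le\Lambda$. Let $J$ be the time interval of $Y$, extended backwards along this step by $\min(d(z,u),\rho)$. Let $z'$ be the point at which $J$ starts, and let $\Delta=\diam(\gamma(J))\ge\diam(Y)$. Balls are convex, so $\gamma(J)\subseteq B(u,16\rho)$. Thus $J\subseteq F_{\lambda/17}$ by \eqref{eq:heavy}.

We have $\mu(B(z',r))\le\Lambda r$ for all $r\ge\Delta$. This is clear if $z'=z$. Otherwise $\Delta\ge\rho$ and $d(z',p)\le17\rho$, so $B(z',r)$ lies in $B(p,18r)$, which has measure at most $18\lambda r$.

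Around each point of $\gamma(J)$ with density above $40\Lambda=4800\lambda$, take a witnessing ball. Its radius $r$ is less than $\Delta$, since otherwise it would lie in $B(z',2r)$ and have measure at most $2\Lambda r$. So these balls all lie in $B(z',2\Delta)$, and the radii of any disjoint subfamily sum to at most $2\Lambda\Delta/(40\Lambda)=\Delta/20$. Fact~\ref{fact:vitali} and Claim~\ref{cl:layers} now give
\[|J\setminus F_{4800\lambda}|\ge\Delta-10\cdot\Delta/20\ge\diam(Y)/2.\]
The intervals $J$ of different passes have disjoint interiors. By \eqref{eq:band}, the passes in this case have total diameter at most $\eta e/6$.

\paragraph*{Shrinking the Leaves}
We have shown that the passes have total diameter at most $\eta e/3$. A leaf $Q$ contains at most $b_0+1$ passes. For each such pass $Y$, with first stop $u$, form the set $Q\cap B(u,\diam(Y))$. Take the union of these sets over each connected component of their intersection graph. Split these unions off from $Q$, one at a time.

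Each pass lies in one union. So the passes do not change, and any step crossing a new region also crosses $Q$. The result is a $(2b_0+1)$-splitting. The diameter of each union is at most twice the total diameter of its passes, which proves the lemma.
\end{proof}

\subsection{Dynamic Program}\label{sec:dp}

Fix $b$. Suppose we are given points $s,t$, an integer $k\ge0$, and a table of costs $\varphi(Q,A,j)\in\mathbb{Q}\cup\{\infty\}$. The table is indexed by $b$-regions $Q$, sets $A\subseteq Q$ of size at most $4(b+1)$, and integers $0\le j\le k$.

A \emph{plan} consists of a walk $S$ from $s$ to $t$, a partition of $V$ into $b$-regions $Q$ that each contain at most $4(b+1)$ points of $S$, and integers $j_Q\ge0$ with sum $k$. Its cost is
\[\len(S)+\sum_Q\varphi(Q,\,Q\cap V(S),\,j_Q).\]
It is a \emph{skeleton plan} if $S$ is a $b$-skeleton and the parts are the leaves of a splitting that witnesses this.

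\begin{lemma}\label{lem:dp}
In time polynomial in $k$ and the input size, we can find a plan that costs no more than any skeleton plan.
\end{lemma}
\begin{proof}
A state consists of a $b$-region $Q$, an integer $j\le k$, and a possibly empty list of at most $b+1$ ordered pairs of points of $Q$. A solution for the state is like a plan, except that it partitions $Q$, has total $j$, and has one walk inside $Q$ for each pair.

We process the states by increasing $|Q|$, and store the cheapest solution obtained in either of two ways.
\begin{itemize}
\item Use $Q$ as the only part, and try all choices of walks with at most four stops each.
\item Partition $Q$ into two $b$-regions, and take stored solutions for them whose totals add up to $j$. Try all ways to arrange their walks into sequences with the required ends. Use every walk once, and join consecutive walks by single steps.
\end{itemize}
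There are polynomially many states and choices. In a skeleton plan, each region of the splitting contains at most $b+1$ maximal subwalks of $S$, and so defines a state. By induction from the leaves, the stored solution for that state costs no more than the corresponding part of the plan. We return the solution for $V$, $k$, and the pair $(s,t)$.
\end{proof}

\subsection{Finding Profitable Cycles}

For weights $\tau\colon V\to\mathbb{R}_{\ge0}$, define
\[\gain_\tau(W)=\tau(W)-\max_{v\in V(W)}\tau(v).\]
To bound gain in terms of length, it is enough to check skeletons.

\begin{lemma}\label{lem:test}
For every $\eps\in(0,1]$, there is a constant $b$ with the following property. If $\gain_\tau(S)\le\len(S)$ for all closed $b$-skeletons $S$, then $\gain_\tau(C)\le(1+\eps)\len(C)$ for all closed walks $C$.
\end{lemma}
\begin{proof}
Let $M=\lceil10/\eps\rceil$ and $\eta=\eps/(2M+8)$. Let $b-1$ be the constant of Lemma~\ref{lem:split} for $q=1$ and $\eta$.

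To \emph{compress} a subwalk $Y$ of a walk $W$, replace it by three stops: its first point, a point of $Y$ with maximum weight, and its last point. The resulting walk $W'$ satisfies
\begin{equation}\label{eq:compress}
\begin{aligned}
\gain_\tau(W)&\le\gain_\tau(W')+\gain_\tau(Y),\\
\len(W')&\le\len(W)-\len(Y)+2\diam(Y).
\end{aligned}
\end{equation}

Call a walk \emph{lean} if each of its subwalks $Y$ has $\len(Y)\le(M+1)\diam(Y)$. We first show, by induction on the number of stops, that a lean walk $W$ from $u$ to $v$ satisfies
\begin{equation}\label{eq:lean}
\gain_\tau(W)\le(1+\eps/2)\len(W)+d(u,v).
\end{equation}
If $\diam(W)=0$, the gain is zero. Otherwise, apply Lemma~\ref{lem:split}. The passes have total diameter at most $\eta\len(W)<\diam(W)$, so each is a proper subwalk, and induction applies to it. Compress all passes and append the stop $u$. This gives a closed $b$-skeleton. By \eqref{eq:compress} and the hypothesis,
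\begin{align*}
\gain_\tau(W)&\le\len(W)+d(u,v)+\sum_Y\big((\eps/2)\len(Y)+3\diam(Y)\big)\\
&\le\len(W)+d(u,v)+(M+4)\eta\len(W).
\end{align*}
This proves \eqref{eq:lean}.

We now prove the lemma by induction on the number of stops of $C$. If no subwalk $Y$ has $\len(Y)>M\diam(Y)$, then \eqref{eq:lean} applies to $C$. Otherwise take a minimal such $Y$. It is lean, because its proper subwalks obey the bound with $M$ and its last step has length at most $\diam(Y)$. It has more than $M$ steps, so compressing it reduces the number of stops. Induction, \eqref{eq:compress}, and \eqref{eq:lean} give
\[\gain_\tau(C)\le(1+\eps)\len(C)-(\eps/2)\len(Y)+5\diam(Y)\le(1+\eps)\len(C).\qedhere\]
\end{proof}

\section{Prize-Collecting Algorithm}\label{sec:pc}

The input to Algorithm~1 is a metric, a root set $A$, and prizes $\pi$. Fix $\eps\in(0,1]$, and let $b$ be the constant of Lemma~\ref{lem:test}. The algorithm runs for $H=1+\lceil\max_vd(v,A)\rceil$ rounds and maintains the following data.

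\paragraph*{Groups}
The points are partitioned into \emph{groups}, which only ever merge. Each group is \emph{active} or \emph{retired}. The \emph{root group} contains $A$ and is always active. The \emph{deadline} of a group, and of its points, is the last round so far in which it was active, or $0$ if there is none. Each point has a \emph{wallet}. The algorithm \emph{buys} closed walks, and each bought walk lies inside one group.

\paragraph*{Clusters}
Each pair of points has a \emph{load}, and is \emph{tight} once its load is at least its distance. The \emph{clusters} are the components formed by the tight pairs and the bought walks, with $A$ regarded as connected.

\paragraph*{Cells}
Let $\cG_j$ be the partition into groups at the start of round $j$. The \emph{level-$j$ classes} form the finest partition in which each member of $\cG_j$, and each walk bought so far, lies in one class. Thus later purchases can merge classes of earlier levels. Every class lies inside a current group, and the classes of level $j$ refine those of level $j+1$.

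A level-$j$ class is a \emph{cell} if it contains a member of $\cG_j$ that was active at the start of round $j$. Cells of different levels count as different cells, even when they are equal as sets. Each cell that does not contain $A$ has one of its points as its \emph{payer}. Let $x_v$ be the number of cells whose payer is $v$.

\paragraph*{Test Vectors}
For $a\in A$, obtain $x^a$ from $x$ by also assigning to $a$ all cells that contain $A$. For a group $K$ and a set $S\subseteq K$, let $g_K(S)$ be the number of cells meeting $S$. This function is submodular. Each cell is assigned to one of its own points, so $x^a(S)\le g_K(S)$, with equality for $S=K$.

Use Fact~\ref{fact:base} to write $x^a|_K$ as a convex combination of greedy vectors. We compute this combination from the cells and payers of $K$ alone, together with $a$ if $K$ is the root group. Lay its coefficients end to end along $[0,1)$. For $\xi\in[0,1)$, the \emph{test vector} $\tau^{a,\xi}$ agrees on each group with the greedy vector whose interval contains $\xi$. There are polynomially many test vectors, and
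\begin{equation}\label{eq:average}
\int_0^1\tau^{a,\xi}\,d\xi=x^a.
\end{equation}
A closed walk $W$ is \emph{profitable} if it meets an active group and $\len(W)<4\theta\gain_\tau(W)$ for some test vector $\tau$.

\begin{lemma}\label{lem:search}
In polynomial time, we can either find a profitable closed walk or conclude that no closed $b$-skeleton is profitable.
\end{lemma}
\begin{proof}
For every $c\ge0$, we have
\[\sum_{v\in V(W)}\min(\tau(v),c)-c\le\gain_\tau(W),\]
with equality when $c$ is the largest weight on $W$. Try every test vector $\tau$, every entry $c$ of $\tau$, and every choice of $s=t$. Apply Lemma~\ref{lem:dp} with $k=1$. Set $\varphi(Q,A',j)=-4\theta\sum_{v\in A'}\min(\tau(v),c)$ if at least $j$ points of $A'$ lie in active groups, and $\varphi(Q,A',j)=\infty$ otherwise. The walk of any plan of cost below $-4\theta c$ is profitable. Conversely, a profitable skeleton gives a skeleton plan of such cost for one of the choices.
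\end{proof}

\begin{framed}
\noindent\textbf{Algorithm 1.} Finding an $A$-family with large prize and small length.
\begin{enumerate}
\item Let the groups be $A$ and the remaining singletons. Set all loads to $0$, and put $\pi(v)$ in the wallet of each $v$. A group other than $A$ is active if its wallet holds at least $4$.

\item For each round $j=1,\dots,H$:
\begin{enumerate}
\item \textbf{Grow.} In each active group other than the root group, a point holding at least $4$ pays $4$. It becomes the payer of the group's level-$j$ cell. Each cluster containing an active group adds $1$ to the load of every pair that crosses it.

\item \textbf{Buy.} While Lemma~\ref{lem:search} finds a profitable walk, buy it, and merge all groups it meets into one active group. When cells of a level merge, the new cell keeps one of their payers, or none if it contains $A$. Each other payer is \emph{released} and gets back $4(1-\theta)$.

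\item \textbf{Retire.} Retire each group, other than the root group, in which every wallet holds less than $4$.

\item \textbf{Merge.} Update the clusters. Merge any active groups that lie in the same cluster.
\end{enumerate}

\item \textbf{Replay.} Reset the loads to $0$. Start with an empty edge set $F$ and with the clusters formed by $A$ and all bought walks. For $j=1,\dots,H$:
\begin{enumerate}
\item Call a cluster \emph{live} if it contains a point whose final deadline is at least $j$. Each live cluster adds $1$ to the load of every pair that crosses it.
\item While a tight pair joins two clusters, add it to $F$ and merge them.
\end{enumerate}

\item \textbf{Prune.} Set $X=V$, and let $F[X]$ denote the edges of $F$ with both ends in $X$. While some non-live cluster $S$ from some replay round is crossed by exactly one edge of $F[X]$, set $X\gets X\setminus S$.

\item Take the bought walks inside $X$ and two copies of $F[X]$. Return an Euler tour of each component, starting at a root.
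\end{enumerate}
\end{framed}

\subsection{Correctness}

\begin{theorem}\label{thm:correct}
Algorithm~1 runs in time polynomial in $H$ and the input size. It returns an $A$-family $\cT$ such that, for every $A$-family $\cC$,
\[\pi(\cT)-\len(\cT)\ge\pi(\cC)-(\alpha+\eps/2)\len(\cC)-10n.\]
\end{theorem}
\begin{proof}
At the start of each round, every group lies in a cluster, and every cluster contains at most one active group. Steps 2(c) and 2(d) ensure that the payments in step 2(a) can be made.

\begin{claim}\label{cl:cells}
A point with deadline $h$ lies in a cell of each level $1,\dots,h$, and in no cell of a higher level.
\end{claim}
\begin{proof}
Starting a new round preserves this, as does merging active groups. Suppose a walk is bought in round $h$, and let $u$ be one of its points in an active group. Groups that the walk does not meet are unaffected. Suppose it meets a group with deadline $h'$, and let $h'<j\le h$. That group belongs to $\cG_j$. So the purchase puts all of it into the level-$j$ class of $u$, which is a cell.
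\end{proof}

\begin{claim}\label{cl:buy}
Buying a profitable walk $W$ causes more than $\len(W)/(4\theta)$ releases, all in the merged group.
\end{claim}
\begin{proof}
Let $\tau$ be a test vector for which $W$ is profitable. On each group, $\tau$ comes from an ordering, and $\tau(v)$ counts the cells whose first point is $v$. The cells containing $v$ are nested. By Claim~\ref{cl:cells}, those counted by $\tau(v)$ therefore have levels exactly $1,\dots,\tau(v)$.

Hence $W$ meets at least $n_j=|\{v\in V(W):\tau(v)\ge j\}|$ distinct cells of level $j$. These merge into one. So the number of releases is at least
\[\sum_j\max(n_j-1,0)=\gain_\tau(W)>\len(W)/(4\theta).\qedhere\]
\end{proof}

Each purchase causes a release, and there are at most $nH$ payments. This bounds the number of purchases, and hence the running time.

From now on, groups, cells, and $x$ refer to the end of step 2. Let $y_v$ be the number of times $v$ was released. Then $v$ paid $x_v+y_v$ times, and its wallet holds
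\begin{equation}\label{eq:wallet}
z_v=\pi(v)-4x_v-4\theta y_v\ge0.
\end{equation}
By Claim~\ref{cl:buy}, the bought walks inside a group $K$ have total length at most $4\theta y(K)$.

The cluster containing $A$ grows in every round, so it equals $V$ after $H-1$ rounds. Thus only the root group is active in round $H$. In particular, $z_v<4$ for every $v$ outside the root group.

\paragraph*{Paying for the Output}

\begin{claim}\label{cl:replay}
Every level-$j$ class lies inside one cluster at the start of replay round $j$.
\end{claim}
\begin{proof}
We show by induction that two statements hold at the start of round $j$. First, each cluster of step 2 lies in a replay cluster. Second, a pair whose ends are in different replay clusters has at least as much load in the replay as in step 2.

A cluster that grows in round $j$ of step 2 contains a point of final deadline at least $j$. So it lies in a live replay cluster, and the load inequality survives the round. Any pair that becomes tight in step 2 therefore ends the round inside a replay cluster. All bought walks lie inside replay clusters from the beginning. This completes the induction.

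The claim follows because each member of $\cG_j$ lies in a cluster of step 2 at the start of round $j$.
\end{proof}

\begin{claim}\label{cl:forest}
The set $X$ is a union of groups that includes the root group. The output is an $A$-family with $V(\cT)=X$, and $\len(F[X])\le2x(X)$.
\end{claim}
\begin{proof}
By the preceding proof, the replay ends with a single cluster. So $F$ is a spanning tree on the initial replay clusters. Pruning removes pendant subtrees and never removes a point of the root group.

A group meeting a non-live cluster of round $j$ has deadline below $j$, and so belongs to $\cG_j$. By Claim~\ref{cl:replay}, it lies inside that cluster. Hence $X$ is a union of groups. The multigraph in step 5 has even degrees, and it is connected once $A$ is contracted. So each of its components contains a root and has an Euler tour.

Fix a replay round $j$. The edges of $F[X]$ between different clusters form a tree on the clusters that meet $X$. After pruning, every non-live node of this tree has degree at least $2$. So if there are $N_j$ live nodes, their degrees sum to at most $2(N_j-1)$. This bounds the load added to $F[X]$ in round $j$.

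Each live node $S$ contains a point $v$ of deadline at least $j$. This point can be pruned only as part of a cluster from a later round, and such a cluster contains all of $S$. Since $S$ meets $X$, we have $v\in X$. By Claims~\ref{cl:cells} and~\ref{cl:replay}, the point $v$ has a level-$j$ cell, and that cell lies in $S\cap X$. Hence at least $N_j-1$ cells of level $j$ have payers in $X$. Every edge of $F$ is tight, so summing over $j$ gives $\len(F[X])\le2x(X)$.
\end{proof}

Let $U=V(\cC)$. By Claim~\ref{cl:forest} and \eqref{eq:wallet},
\begin{equation}\label{eq:output}
\pi(\cT)-\len(\cT)\ge\pi(X)-4x(X)-4\theta y(X)=z(X)\ge z(U)-4n.
\end{equation}
The last inequality holds because $X$ contains the root group.

\paragraph*{Bounding What $U$ Pays}
By shortcutting, we may assume that $\cC$ visits each non-root point at most once, that each of its walks contains exactly one root, and that it has at most $2n$ steps.

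\begin{claim}\label{cl:moats}
We have $x(U)+y(U)\le\len(\cC)/2+2n$.
\end{claim}
\begin{proof}
The points of $U$ that pay in a given round lie in distinct growing clusters, none of which contains a root. Each such cluster is crossed by at least two steps of $\cC$. A pair receives no more load once it is tight, so its final load is less than its distance plus $2$. Summing over the steps of $\cC$ gives $2(x(U)+y(U))\le\len(\cC)+4n$.
\end{proof}

\begin{claim}\label{cl:left}
We have $4\theta x(U)\le(1+\eps)\len(\cC)$.
\end{claim}
\begin{proof}
Fix a final test vector $\tau=\tau^{a,\xi}$. Suppose some closed $b$-skeleton $S$ has $\len(S)<4\theta\gain_\tau(S)$. Let $h$ be the largest deadline of a group meeting $S$. The gain is positive, so $h\ge1$.

Consider the end of step 2(b) in round $h$. Every final group meeting $S$ already had its final points, cells, and payers, and one of these groups was active. So the vector $\tau^{a,\xi}$ of that moment agreed with $\tau$ on $V(S)$, and $S$ was profitable. By Lemma~\ref{lem:search}, step 2(b) would not have ended. Hence there is no such $S$.

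Lemma~\ref{lem:test}, applied to $4\theta\tau$, now gives $4\theta\gain_\tau(C)\le(1+\eps)\len(C)$ for every closed walk $C$. Let $C$ be a walk of $\cC$ with root $a$. All entries of test vectors are at most $H$, and $x^a_a=H$. By \eqref{eq:average}, we have $\tau^{a,\xi}(a)=H$ for every $\xi$. So $a$ has maximum weight, and $\gain_\tau(C)=\tau(V(C)\setminus\{a\})$. Roots never pay, so averaging over $\xi$ gives $4\theta x(C)\le(1+\eps)\len(C)$. Sum this over the walks of $\cC$.
\end{proof}

Combining Claims~\ref{cl:moats} and~\ref{cl:left}, we get
\begin{align*}
z(U)&=\pi(U)-4\theta\big(x(U)+y(U)\big)-4(1-\theta)x(U)\\
&\ge\pi(U)-\big(2\theta+(1/\theta-1)(1+\eps)\big)\len(\cC)-8\theta n.
\end{align*}
Since $1/\theta-1<1/2$ and $8\theta<6$, the theorem follows from \eqref{eq:output}.
\end{proof}

\section{Applications}\label{sec:app}

We first remove the additive error and the dependence on $H$.

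\begin{lemma}\label{lem:worth}
For every fixed $\eps\in(0,1]$, we can find in polynomial time an $A$-family $\cT$ such that, for every $A$-family $\cC$,
\[\pi(\cT)-\len(\cT)\ge\pi(\cC)-(\alpha+\eps)\len(\cC).\]
\end{lemma}
\begin{proof}
Let $\cC$ maximize the right side. If $\len(\cC)=0$, the empty family works. Otherwise $\len(\cC)$ lies between the least positive distance and $2n\diam(V)$. So we can try polynomially many powers of two as common scaling factors for distances and prizes, one of which gives $20n/\eps\le\len(\cC)\le40n/\eps$.

For each factor, delete the points farther than $40n/\eps$ from $A$ and run Algorithm~1, which then has $H=O(n/\eps)$. For the correct factor, $\cC$ survives and $10n\le(\eps/2)\len(\cC)$. Return the candidate that maximizes prize minus length in the original units.
\end{proof}

\noindent\textbf{Theorem~\ref{thm:lmp}.} \emph{In undirected graphs, \textsf{Prize-Collecting TSP} has a deterministic polynomial-time LMP $1.829$-approximation.}
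\begin{proof}
Choose $\eps$ so that $\alpha+\eps=1.829$. Apply Lemma~\ref{lem:worth} with $A=\{r\}$ and prizes $1.829\pi$, and concatenate the walks. Subtracting both sides of its guarantee from $1.829\pi(V)$ gives the LMP inequality.
\end{proof}

Next we meet a length bound, up to twice the diameter. Define
\[\beta(a)=a+\frac1{16a-8}=\frac{(4a-1)^2}{8(2a-1)}.\]

\begin{lemma}\label{lem:quota}
Fix $\eps\in(0,1/100]$, and let $a=(\alpha+\eps)(1+\eps)^2$. Suppose we are given a metric of diameter $D$, roots $A$, rewards $w$, and a quota $k\le w(V)$. Let $\ell^*$ be the least length of an $A$-family with reward at least $k$. In polynomial time, we can find an $A$-family with reward at least $k/\beta(a)$ and length at most $\ell^*+2D$.
\end{lemma}
\begin{proof}
We first show how to \emph{trim} a family $\cT$ of length $\ell>0$ to a fraction $f\in[0,1]$. Lay its walks end to end around a circle of circumference $\ell$. A uniformly random arc of length $f\ell$ contains each stop with probability at least $f$. The stops in an arc form complete walks and at most two fragments. The fragments can be closed up through roots with at most two extra steps in total. So for any nonnegative weights, some $A$-family of length at most $f\ell+2D$ has at least an $f$ fraction of the weight of $\cT$. We find it by trying all arcs that begin at a stop.

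If $\ell^*=0$, return the empty family. Otherwise, try polynomially many powers of $1+\eps$ as guesses for $\ell^*$. For each guess, generate all the families described below. Return the shortest one with reward at least $k/\beta(a)$. For the correct guess, we choose units so that $k=1$ and $1\le\ell^*\le1+\eps$.

Let $\cT_\sigma$ be the output of Lemma~\ref{lem:worth} for the prizes $w/\sigma$. Then
\begin{equation}\label{eq:line}
w(\cT_\sigma)\ge\sigma\len(\cT_\sigma)+1-\sigma a/(1+\eps).
\end{equation}
Start with $\sigma=1/a$, and divide $\sigma$ by $1+\eps$ until it is at most $1/5$.

If the first family is longer than $1$, trim it to the fraction $1/\len(\cT_\sigma)$. This leaves reward at least $1/a$. If the last family has length at most $1$, then its reward is at least $1-a/5\ge3/5$. Both values exceed $1/\beta(a)$.

Otherwise, for some $\sigma<1/a$, the families $\cT_{(1+\eps)\sigma}$ and $\cT_\sigma$ have lengths $\ell_1\le1<\ell_2$. Put $v=1-\sigma a>0$. By \eqref{eq:line}, their rewards satisfy $w_i\ge v+\sigma\ell_i$. We form two candidates, each of length at most $1+2D$.
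\begin{itemize}
\item Keep the first family. Add the second, trimmed to $f=(1-\ell_1)/\ell_2$ with respect to the reward that the first family misses. The reward is at least
\[(1-f)w_1+fw_2\ge v+\sigma(1-f\ell_1)\ge v+\sigma-\frac{\sigma}{4\ell_2}.\]
\item Take only the second family, trimmed to $f=1/\ell_2$. The reward is at least $\sigma+v/\ell_2$.
\end{itemize}
Average these bounds with weights proportional to $4v$ and $\sigma$. The terms involving $\ell_2$ cancel, so one candidate has reward at least $(2v+\sigma)^2/(4v+\sigma)$. Now
\[2v+\sigma=\frac{2a-1}{4a-1}\,(4v+\sigma)+\frac{2}{4a-1}\,(v+a\sigma),\]
and $v+a\sigma=1$. By the AM--GM inequality, $(2v+\sigma)^2\ge(4v+\sigma)/\beta(a)$.
\end{proof}

\noindent\textbf{Theorem~\ref{thm:orient}.} \emph{In undirected graphs, \textsf{Orienteering} has a deterministic polynomial-time $1.876$-approximation.}
\begin{proof}
Fix a large integer $q$, let $\eps=1/q$, and let $a$ be as in Lemma~\ref{lem:quota}. We assume $d(s,t)\le L$, since otherwise there is no feasible walk. Delete all points $v$ with $d(s,v)+d(v,t)>L$. The largest remaining reward $w_{\max}$ is then at most the optimum, and we may assume it is positive. Round the rewards down to multiples of $\eps w_{\max}/n$. This loses at most an $\eps$ fraction of the optimum. After scaling, the rewards are integers of size at most $n/\eps$.

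Let $b$ be the constant of Lemma~\ref{lem:split} for $q$ and $\eta=1/(2q)$. For $A\ne\emptyset$ and $j\le w(Q)$, let $\varphi(Q,A,j)$ be the length of the family that Lemma~\ref{lem:quota} returns for the metric $Q$, roots $A$, and quota $j$. Set $\varphi(Q,\emptyset,0)=0$, and set all other entries to $\infty$.

For each integer $k\le w(V)$, compute a plan using Lemma~\ref{lem:dp}. Take the largest $k$ whose plan costs at most $L$. Splice the closed walks for each part into the plan's walk, at their roots. The result is a walk from $s$ to $t$ of length at most $L$. The parts are disjoint, so its reward is at least $k/\beta(a)$.

It remains to show that $k$ is large. Let $W^*$ be an optimal walk, with reward $w^*$. We may assume it repeats no point, except that possibly $s=t$. Cut it into pieces, ending a piece as soon as the reward gathered after its first stop exceeds $w^*/q$. There are at most $q$ pieces, and the interior of each has reward at most $w^*/q$. Let $e$ be their total excess. Replace a piece of largest excess by a single step. The new walk $W$ satisfies
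\[w(W)\ge(1-\eps)w^*,\qquad\len(W)\le L-e/q,\qquad\ex_q(W)\le e.\]

Apply Lemma~\ref{lem:split} to $W$. Replacing each pass by its two ends gives a $b$-skeleton $S$. For each leaf $Q$, set $j_Q=w(Q\cap V(W))$. If $Q$ meets $W$, then closing up each of its passes with one step gives a $(Q\cap V(S))$-family with reward $j_Q$. By Lemma~\ref{lem:quota},
\[\varphi(Q,Q\cap V(S),j_Q)\le\sum_{Y\text{ in }Q}\big(\len(Y)+\diam(Y)\big)+2\diam(Q).\]
Also $\len(S)\le\len(W)-\sum_Y\len(Y)+\sum_Y\diam(Y)$. So this skeleton plan costs at most
\[\len(W)+2\sum_Y\diam(Y)+2\sum_{Q\text{ meeting }W}\diam(Q)\le L-e/q+2\eta e=L.\]
Hence $k\ge w(W)$, and the approximation ratio is at most $\beta(a)/(1-\eps)^2$. As $q$ grows, this tends to
\[\beta(\alpha)=\frac{64}{35}+\frac{35}{744}<1.8757.\]
A sufficiently large constant $q$ therefore gives the theorem.
\end{proof}

\section{Conclusion}\label{sec:concl}

We have shown that undirected \textsf{Orienteering} can be approximated within a factor smaller than two. Several questions remain.

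\begin{enumerate}
\item Can \textsf{Min-Excess Path} or \textsf{$k$-TSP}~\cite{Garg} be approximated within a factor below $2$? Our results do not show this. Lemma~\ref{lem:quota} gives up part of the quota, while these problems require all of it.

\item Is there an LMP $3/2$-approximation for \textsf{Prize-Collecting TSP}? Our constant comes from making irrevocable purchases at a single threshold. Optimizing that threshold only gives $2\sqrt2-1+\eps$.

\item The $3.59$-approximation for \textsf{Minimum Latency}~\cite{CGRT} also doubles trees. Can the tours constructed here improve it?

\item Can ratio $2$ be beaten with a practical running time? The exponent of our algorithm comes from enumerating $b$-regions.
\end{enumerate}

\appendix

\section{Additional Related Work}\label{sec:related}

\paragraph*{Other Algorithms for Orienteering}
Chen and Har-Peled~\cite{CH} gave an approximation scheme for Euclidean spaces of fixed dimension. The device of discarding one of $q$ pieces to create slack proportional to $\ex_q$ is theirs. Friggstad and Swamy~\cite{FS} obtained constant ratios by rounding compact linear programs. Paul et al.~\cite{Paul} gave a primal-dual $2$-approximation for closed tours with no prescribed vertex.

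\paragraph*{Dynamic Programs over Sparse Cuts}
The recurrence in Lemma~\ref{lem:dp} is of the kind used by Arora~\cite{Arora}. Bartal, Gottlieb, and Krauthgamer~\cite{BGK} treat the sparse and dense parts of a tour separately in doubling metrics. Lemma~\ref{lem:split} makes no assumption on the metric, because its packing bounds come from the walk itself. Traub, Vygen, and Zenklusen~\cite{TVZ} use cuts with few crossings to reduce \textsf{Path TSP} to \textsf{TSP}. Li~\cite{Li} gives a reduction from paths to tours for the ordinary prize-collecting objective.

\paragraph*{Moats and Contraction}
Growing moats with prescribed stopping times goes back to~\cite{GKPR,KLS}, and contracting components according to their relative saving goes back to Zelikovsky~\cite{Zel}. Our replay follows the combination of these ideas by Gupta and Traub~\cite{GT}, who build on~\cite{AGHJM}. Our purchases differ in that they take place during the growth, may join points with different deadlines, and may be arbitrarily large. Accepting an item when its value exceeds a fixed multiple of its cost is a known rule in streaming submodular maximization~\cite{KMFK}. Combining the solutions for two nearby multipliers is standard in Lagrangian relaxation~\cite{CRW}.

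\end{document}
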